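\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\H{\mathcal{H}}
\def\I{\mathcal{I}}
\def\W{\mathcal{W}}
\def\Cm{\mathbb{C}}
\def\Dm{\mathbb{D}}
\def\Rm{\mathbb{R}}
\def\Sm{\mathbb{S}}
\def\db{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}

\title{Attenuated ray transforms and boundary rigidity\\ with partial data on simple surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ray transforms on a simple Riemannian surface when measurements are restricted to an arbitrary open set $\Gamma$ of unoriented geodesics. We prove that the unattenuated X-ray transform over scalar distributions governs the other problems: wherever its missing values are determined by its values on $\Gamma$, so are the missing values of every attenuated, tensor or non-Abelian ray transform, and those of the scattering relation of the metric. In particular, if $\Gamma$ determines the distributions supported in a convex domain, then the travel times along $\Gamma$ determine the metric in that domain up to isometry, among all simple metrics. We also show that $\Gamma$ has this property if and only if some function supported in $\Gamma$ has a positive and strictly subharmonic backprojection. Uniqueness with partial data therefore persists under perturbations of the metric. No analyticity, smallness or visibility of singularities is assumed. The main tool is a Runge theorem for first integrals of the geodesic flow.
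\end{abstract}

\section{Introduction}

This article deals with ray transforms on surfaces when only some of the rays can be measured. Let $(N,g)$ be a smooth simple surface, that is, a non-trapping Riemannian disc with strictly convex boundary and no conjugate points. Write $SN$ for its unit circle bundle and $\varphi_t$ for the geodesic flow. We identify the space $\G$ of oriented geodesics with the set of strictly inward unit vectors based on $\partial N$, and denote by $T(x,v)$ the length of the geodesic $(x,v)\in\G$. For an attenuation $a\in C^\infty(N)$ and a function $f$ on $SN$, the attenuated ray transform is
\[
I_af(x,v)=\int_0^{T(x,v)} f(\varphi_t(x,v))\exp\Big(\int_0^t a(\varphi_s(x,v))\,ds\Big)\,dt,\qquad (x,v)\in\G .
\]
We write $I$ when $a=0$, and $I_0$ for the restriction of $I$ to functions on $N$. Two nonlinear relatives will also be considered: the parallel transport of a matrix connection and Higgs field along geodesics, and the scattering relation $\alpha_g(x,v)=\varphi_{T(x,v)}(x,v)$ of the metric. In a {\em partial data} problem, the unknown is supported in a convex domain $M\subset N^\circ$ and the measurements are restricted to an open set $\Gamma\subset\G$. We always assume that $\Gamma$ is invariant under reversal of orientation.

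For $\Gamma=\G$, uniqueness is known in all these problems. Pestov and Uhlmann \cite{PU} proved boundary rigidity. Salo and Uhlmann \cite{SU} proved injectivity of $I_a$ by means of holomorphic integrating factors. Monard \cite{Mo} constructed such factors from explicit right-inverses of backprojection operators, and derived reconstruction formulas from them. Tensor fields were treated in \cite{PSU2}, and connections and Higgs fields in \cite{PSU1,PS}.

For partial data, the known results concern particular sets $\Gamma$. In the Euclidean plane, the exterior and limited angle problems for $I_0$ have unique solutions and the interior problem in a disc does not \cite{Na}. The limited angle result extends to $I_a$ \cite{No}, but uniqueness is lost for general smooth weights \cite{Bo1}. Support theorems hold for analytic weights and metrics \cite{BQ,Kr}, and local results near a convex boundary point hold in dimension at least three \cite{UV,SUV}. For smooth surfaces, local injectivity and local lens rigidity near a convex boundary point were obtained very recently, together with global consequences on non-trapping surfaces \cite{A1,A2}. Those two papers are not used below. For general $\Gamma$, the passage from the linear to the nonlinear problem in \cite{StU} applies to pairs of close metrics, and requires every covector to be conormal to a measured geodesic. Without such a condition there is in general no stability in Sobolev norms, and perturbation arguments are unavailable.

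Two questions thus arise: $(i)$ does a set $\Gamma$ which suffices for $I_0$ also suffice in the presence of attenuation, and for the nonlinear problems, and $(ii)$ which sets $\Gamma$ suffice? We answer both, for every simple surface and every $\Gamma$.

Concerning $(i)$, let $\widehat\Gamma$ be the largest open set of geodesics on which $I_0f$ is determined by $I_0f|_\Gamma$, as $f$ ranges over the distributions supported in $M$. Theorems \ref{thm:transfer} and \ref{thm:three} show that attenuated transforms, parallel transports and scattering relations are also determined on $\widehat\Gamma$ by their values on $\Gamma$. When $\widehat\Gamma=\G$, the full data theorems above therefore hold with data on $\Gamma$ alone (Corollary \ref{cor:complete}). This includes boundary rigidity, with no assumption that the two metrics are close.

Concerning $(ii)$, Theorem \ref{thm:criterion} shows that $\widehat\Gamma=\G$ if and only if there is a real $h\in C_c^\infty(\Gamma)$ whose backprojection satisfies
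\begin{equation}\label{eq:P}
I_0^\star h>0\quad\text{and}\quad \Delta_g I_0^\star h>0\qquad\text{on }M .
\end{equation}
A single function thus certifies uniqueness for all the problems at once. Since the inequalities are strict, uniqueness is an open condition on the metric, however ill-posed the problem may be.

Both answers rest on a Runge theorem (Theorem \ref{thm:runge}): first integrals of $\varphi_t$ with finitely many negative Fourier modes are dense among all first integrals. In the Euclidean plane this follows from the Weierstrass theorem. For a general metric we prove it by deforming holomorphic curves in the transport twistor space of Bohr and Paternain \cite{BP}. The converse to $(i)$ is not proved here: when \eqref{eq:P} fails we obtain a null distribution for $I_0$, but we do not construct counterexamples to the attenuated or nonlinear problems.

\paragraph{Outline.} Section \ref{sec:prelim} fixes notation and recalls the surjectivity results that we need. The Runge theorem is proved in Section \ref{sec:runge}. Section \ref{sec:transfer} treats question $(i)$ and Section \ref{sec:criterion} treats question $(ii)$, using a lemma on velocity averages whose proof is deferred to Appendix \ref{sec:app}. Section \ref{sec:examples} gives two examples.

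\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Fourier analysis on the unit circle bundle}

Let $X$ generate the geodesic flow, let $V$ generate the rotations of the fibers, and put $X_\perp=[X,V]$. These fields preserve the Liouville measure and satisfy
\[
[V,X_\perp]=X,\qquad [X,X_\perp]=-\kappa V,
\]
where $\kappa$ is the Gaussian curvature. Functions and distributions on $SN$ expand into {\em modes}, $u=\sum_{k}u_k$ with $Vu_k=iku_k$. We write $\Omega_k$ for the smooth functions of mode $k$, and $u_{\ge n}$, $u_{\le n}$ for the partial sums. The fiber average $u_0$ is regarded as a function on $N$. We have $X=\eta_++\eta_-$ and $iX_\perp=\eta_+-\eta_-$ with $\eta_\pm:\Omega_k\to\Omega_{k\pm1}$. The fiberwise Hilbert transform $Hu=-i\sum_k\operatorname{sgn}(k)u_k$ preserves real functions.

We call $u$ {\em holomorphic} if it has no negative modes, and {\em meromorphic} if it has only finitely many. Both classes are stable under products.

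Using global isothermal coordinates, identify $N$ with the closed unit disc $\overline\Dm$, with $g=e^{2\lambda}|dz|^2$. Let $\omega=e^{i\theta}$ be the direction of a unit vector, so that $V=\partial_\theta$. A smooth holomorphic function on $SN$ extends smoothly to $Z=N\times\{|\omega|\le1\}$, holomorphically in $\omega$. On such functions, with $\partial=\partial_z$,
\[
\omega e^\lambda X=Y:=\db+\omega^2\partial+(\omega\db\lambda-\omega^3\partial\lambda)\,\partial_\omega ,
\]
and $Xw=0$ on $SN$ implies $Yw=0$ on $Z$.

\subsection{First integrals}

A {\em convex domain} is a closed disc $M\subset N^\circ$ with smooth, strictly convex boundary. It is itself simple, and every geodesic of $N$ meets $M$ and $M^\circ$ in intervals. It has arbitrarily small neighborhoods which are convex domains. If $M$ is a convex domain or $M=N$, set
\[
\I(M)=\{w\in C^\infty(SM):Xw=0\},
\]
and let $\A(M)\subset\B(M)\subset\I(M)$ be the subalgebras of holomorphic and of meromorphic elements. First integrals are also viewed as functions on the set of geodesics meeting $M$. Conversely, $h\in C_c^\infty(\G)$ extends to $h^\sharp\in\I(N)$, which is even on the fibers when $h$ is {\em symmetric}, i.e. invariant under reversal. Santal\'o's formula reads
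\begin{equation}\label{eq:santalo}
\int_{SN}\Phi\,h^\sharp=\int_\G h\,I\Phi\,d\mu ,
\end{equation}
where $d\mu=\cos\vartheta\,d\vartheta\,ds$, $s$ is arclength on $\partial N$ and $\vartheta$ is the angle with the inner normal. Hence $I_0^\star h=2\pi(h^\sharp)_0$. Symmetrizing $h$ does not change $I_0^\star h$.

If $F\in\I(M)$ is even, then $F+iHF=F_0+2F_{\ge2}$. Since $\eta_+F_{k-1}+\eta_-F_{k+1}=0$ for all $k$, we find
\begin{equation}\label{eq:comm}
X(F+iHF)=\eta_-F_0-\eta_+F_0=-iX_\perp F_0 ,
\end{equation}
a special case of the commutator formula of \cite{PU}. We use the following known results.

\begin{proposition}\label{prop:known}
Let $M$ be a simple surface.
\begin{enumerate}
\item[(a)] {\rm\cite{PU}} The map $w\mapsto w_0$ sends $\I(M)$ onto $C^\infty(M)$.
\item[(b)] {\rm\cite{SU}, \cite[Theorem 4.1]{PSU1}} Every $a\in\Omega_{-1}\oplus\Omega_0\oplus\Omega_1$ equals $Xb$ for some holomorphic $b\in C^\infty(SM)$.
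\item[(c)] {\rm\cite{BP}} If $A\in C^\infty(SM,\Cm^{r\times r})$ has no modes below $-1$, there is $R\in C^\infty(SM,GL_r(\Cm))$ with $XR+AR=0$ such that $R$ and $R^{-1}$ are holomorphic.
\end{enumerate}
\end{proposition}

By the open mapping theorem for Fr\'echet spaces, (a) and (b) come with estimates. For each $l$ there are $l'$ and $C$ such that the solution can be chosen with $C^l$ norm at most $C$ times the $C^{l'}$ norm of the datum.

\subsection{Invisible distributions and the completion of a set of geodesics}

For a compact set $K\subset N^\circ$, let $\E'(K)$ be the space of distributions on $N^\circ$ supported in $K$. For $f\in\E'(K)$, the distribution $I_0f$ on $\G$ is defined by $\langle I_0f,h\rangle=\langle f,I_0^\star h\rangle$. We call $f$ {\em invisible} if $I_0f=0$ on $\Gamma$. The {\em completion} of $\Gamma$ relative to a convex domain $M$ is
\[
\widehat\Gamma=\G\setminus\overline{\bigcup\{\supp I_0f:\ f\in\E'(M)\text{ invisible}\}} .
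\]
It is open, invariant under reversal, and contains $\Gamma$. We say that $\Gamma$ is {\em complete} for $K$ if $0$ is the only invisible element of $\E'(K)$. By Proposition \ref{prop:known}(a), $I_0f=0$ implies $f=0$. Thus $\Gamma$ is complete for $M$ exactly when $\widehat\Gamma=\G$.

\section{A Runge theorem for first integrals}\label{sec:runge}

\begin{theorem}\label{thm:runge}
Let $M$ be a convex domain and $l\ge1$. Every $F\in\I(N)$ is a limit in $C^l(SM)$ of elements of $\B(M)$.
\end{theorem}

We first approximate $F$ by quotients of holomorphic first integrals. We then move the zeros of the denominator to $\{\omega=0\}$ without letting them touch $SM$. This is the idea of Oka's criterion for polynomial convexity, see \cite{St}. The zero sets will be graphs $\omega=m(z)$ to which $Y$ is tangent, that is, solutions of
\begin{equation}\label{eq:graph}
\db m+m^2\partial m=m\,\db\lambda-m^3\partial\lambda .
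\end{equation}
For $w\in\A(N)$ and any function $m$ with $|m|<1$, the equation $Yw=0$ and the chain rule give
\begin{equation}\label{eq:chain}
(\db+m^2\partial)\,[w(z,m(z))]=\partial_\omega w(z,m(z))\,\big(\db m+m^2\partial m-m\,\db\lambda+m^3\partial\lambda\big).
\end{equation}

\subsection{Holomorphic first integrals of almost constant modulus}

Embed $N$ in the interior of a simple surface $N_1$ and identify $\partial N_1$ with $\Sm^1\subset\Cm$. Let $\sigma(x,v)\in\Sm^1$ be the point where the geodesic through $(x,v)$ leaves $N_1$. Then $\sigma\in\I(N)$ and, by simplicity, $\sigma$ restricts to a diffeomorphism on each fiber. We orient $\partial N_1$ so that $\beta:=-i\bar\sigma V\sigma>0$.

\begin{lemma}\label{lem:inner}
Let $l\ge1$ and $F\in\I(N)$. There are $w_n\in\A(N)$ with $\|w_n-F\sigma^n\|_{C^l(SN)}=O(n^{-\infty})$. Let $s_n$ denote such a sequence for $F=1$. Then:
\begin{enumerate}
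\item[(a)] $w_n/s_n\to F$ in $C^l(SN)$;
\item[(b)] $s_n\to0$ uniformly on $N\times\{|\omega|\le r\}$ for each $r<1$;
\item[(c)] for large $n$, the function $s_n-\frac12$ has exactly $n$ zeros $m_1(z),\dots,m_n(z)$ in each fiber of $Z$. They are simple, and the $m_j$ are smooth solutions of \eqref{eq:graph} on $N$ with $0<|m_j|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in C^\infty(SN)$ and $k<0$. The phase in $\int p\,\sigma^ne^{-ik\theta}\,d\theta$ has derivative $n\beta+|k|\ge c(n+|k|)$. Repeated integration by parts therefore gives
\begin{equation}\label{eq:phase}
(p\sigma^n)_{\le-1}=O(n^{-\infty})\quad\text{in }C^\infty(SN).
\end{equation}
The function $X\big((F\sigma^n)_{\ge0}\big)=-X\big((F\sigma^n)_{\le-1}\big)$ thus lies in $\Omega_{-1}\oplus\Omega_0$ and is $O(n^{-\infty})$. By Proposition \ref{prop:known}(b), it equals $Xb_n$ with $b_n$ holomorphic and $O(n^{-\infty})$ in $C^l$. Put $w_n=(F\sigma^n)_{\ge0}-b_n$.

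Since $\|\sigma^{-n}\|_{C^l}=O(n^l)$, we have $\sigma^{-n}w_n\to F$ and $\sigma^{-n}s_n\to1$ in $C^l$, which is (a). The $s_n$ are uniformly bounded, and one integration by parts shows that each fixed Fourier coefficient of $\sigma^n$ tends to $0$ uniformly on $N$. This gives (b).

For large $n$ we have $|s_n-\frac12-\sigma^n|<1$ on $SN$, so $s_n-\frac12$ has $n$ zeros in each open fiber by the argument principle. Let $t_n=(\sigma^n/\beta)_{\ge0}$. On $SN$ we have $\omega\partial_\omega s_n=-iVs_n=n\beta\sigma^n+O(n^{-\infty})$. With \eqref{eq:phase}, this yields
\[
n^{-1}t_n\,\omega\,\partial_\omega s_n-s_n^2=O(n^{-\infty})
\]
on $SN$, hence on $Z$ by the maximum principle in $\omega$. Therefore $\omega\,\partial_\omega s_n\ne0$ wherever $s_n=\frac12$. The zeros are thus simple and nonzero. They form a smooth covering of the disc $N$, which is a union of $n$ graphs. These satisfy \eqref{eq:graph} by \eqref{eq:chain}.
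\end{proof}

\subsection{Deforming a graph to the zero section}

The next lemma uses the continuity method for nonlinear Riemann--Hilbert problems, as in \cite{Fo}. The a priori bound comes from Lemma \ref{lem:inner}.

For $p>2$, let $\W_p$ be the real Banach space of all $\ell\in W^{1,p}(\Dm)$ with $\re\ell=0$ on $\partial\Dm$ and $\ell(1)=0$. We need the following classical fact, see \cite{Ve,AIM}.
\begin{quote}
$(*)$ For each $k<1$ there are $p>2$ and $C$ such that, for all measurable $\nu$ with $|\nu|\le k$, the operator $\db+\nu\partial:\W_p\to L^p(\Dm)$ is invertible, with inverse of norm at most $C$.
\end{quote}
Indeed, $\db:\W_p\to L^p$ is invertible. The operator $S=\partial\db^{-1}$ is an $L^2$ isometry, because $\int_\Dm(|\partial\ell|^2-|\db\ell|^2)=\oint\re\ell\;d\im\ell=0$. By interpolation $k\|S\|_{L^p\to L^p}<1$ for $p$ close to $2$, and a Neumann series inverts $Id+\nu S$.

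\begin{lemma}\label{lem:path}
Let $M$ be a convex domain, and let $m\in C^\infty(N)$ solve \eqref{eq:graph} with $0<|m|<1$. There is a continuous path $[0,\infty]\ni t\mapsto m_t\in C^\infty(M)$ of solutions of \eqref{eq:graph} with $|m_t|<1$, $m_0=m$ and $m_\infty=0$.
\end{lemma}

\begin{proof}
Write $m=e^L$ with $L$ smooth, and look for $m_t=e^{L+\ell-t}$ with $\ell\in\W_p$ and $t\ge0$. Equation \eqref{eq:graph} becomes
\begin{equation}\label{eq:ell}
\mathcal F(t,\ell):=\db(\ell+L-\lambda)+m_t^2\,\partial(\ell+L+\lambda)=0 ,
\end{equation}
and $\mathcal F(0,0)=0$. We consider solutions with $\max_N|m_t|<1$, which is an open condition.

{\bf Step 1: a priori bounds.} Let $r=\max_{\partial N}|m|<1$. By Lemma \ref{lem:inner}, we can fix $n$ such that $|s_n|\le\frac12$ for $|\omega|\le r$ and $|s_n|\ge\frac34$ for $|\omega|=1$. Choose $k<1$ such that $|s_n|>\frac12$ for $|\omega|>k$, and take $p$ from $(*)$.

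Consider a solution of \eqref{eq:ell}. By \eqref{eq:chain}, the function $q(z)=s_n(z,m_t(z))$ solves the Beltrami equation $\db q+m_t^2\partial q=0$, so it obeys the maximum principle \cite{AIM}. On $\partial N$ we have $|m_t|=e^{-t}|m|\le r$, hence $|q|\le\frac12$. It follows that $|q|\le\frac12$ on $N$, and so $|m_t|\le k$ on $N$. Now \eqref{eq:ell} shows that $\db\ell+m_t^2\partial\ell$ is uniformly bounded. By $(*)$, $\|\ell\|_{W^{1,p}}\le C$ with $C$ independent of $t$.

{\bf Step 2: continuation.} The map $\mathcal F:\Rm\times\W_p\to L^p$ is $C^1$. At a solution,
\[
D_\ell\mathcal F=\db+m_t^2\partial+c,\qquad\partial_t\mathcal F=-c,\qquad c:=2m_t^2\,\partial(\ell+L+\lambda),
\]
and $c$ is bounded in $L^p$ by Step 1. By $(*)$ we can solve $(\db+m_t^2\partial)\varrho=c$ with $i\varrho\in\W_p$. Since $\varrho$ is real on $\partial\Dm$, multiplication by $e^{\varrho}$ is an automorphism of $\W_p$. Moreover
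\[
D_\ell\mathcal F=e^{-\varrho}\circ(\db+m_t^2\partial)\circ e^{\varrho},
\]
so $D_\ell\mathcal F$ is invertible with uniformly bounded inverse. The implicit function theorem gives a path of solutions $\ell_t$ with $\ell_0=0$ and uniformly bounded derivative in $\W_p$. At a finite endpoint of its interval of existence, the path converges to a solution with $|m_t|\le k$, and can be continued. It therefore exists for all $t\ge0$.

{\bf Step 3: regularity.} The $\ell_t$ are bounded in a H\"older space. The interior Schauder estimates for the Beltrami operator \cite{AIM}, applied repeatedly to \eqref{eq:ell}, bound them in $C^j(M)$ for every $j$. Hence $t\mapsto m_t$ is continuous in $C^\infty(M)$, and $m_t\to0$ there as $t\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:runge}}

Let $\mathfrak B$ be the closure of $\B(M)$ in the Banach algebra $C^l(SM)$. Along a continuous path of nowhere vanishing elements of $\mathfrak B$, the property $1/w\in\mathfrak B$ holds everywhere or nowhere. Indeed, nearby elements $w,w'$ of the path satisfy $\|1-w'/w\|<1$ and $\|1-w/w'\|<1$. A Neumann series then shows that $1/w\in\mathfrak B$ if and only if $1/w'\in\mathfrak B$.

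{\bf Step 1: defining functions of graphs.} Let $m\in C^\infty(M)$ solve \eqref{eq:graph} with $|m|<1$. The polynomial $Y(\omega-m)$ in $\omega$ vanishes at $\omega=m$. Dividing, we find $X(\omega-m)=a_m(\omega-m)$, where
\[
a_m=e^{-\lambda}\omega^{-1}\big(\db\lambda-(\omega^2+\omega m+m^2)\partial\lambda-(\omega+m)\partial m\big)\in\Omega_{-1}\oplus\Omega_0\oplus\Omega_1 .
\]
If $b$ is a holomorphic solution of $Xb=a_m$, then $w=(\omega-m)e^{-b}$ belongs to $\A(M)$ and has no zeros on $SM$. Call $m$ {\em good} if $1/w\in\mathfrak B$. This does not depend on $b$, since two choices of $w$ differ by a unit of $\A(M)$. The solution $m=0$ is good, because $\omega^{-1}e^b\in\B(M)$.

If $m'\to m$ in $C^\infty(M)$, the estimate in Proposition \ref{prop:known}(b), applied to $a_{m'}-a_m$, lets us choose $b'\to b$ in $C^l$. Then $w'\to w$ in $C^l$, so $m'$ is eventually good if and only if $m$ is. Goodness is therefore constant along the path of Lemma \ref{lem:path}. Hence the solutions $m_1,\dots,m_n$ of Lemma \ref{lem:inner}(c) are all good.

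{\bf Step 2: inverting $s_n$.} Let $w^{(1)},\dots,w^{(n)}$ be the corresponding functions from Step 1. The first integral $w^{(1)}\cdots w^{(n)}/(s_n-\frac12)$ extends holomorphically to each fiber, so it belongs to $\A(M)$. It follows that $1/(s_n-\frac12)\in\mathfrak B$. For large $n$, the functions $s_n-c$ with $0\le c\le\frac12$ have no zeros on $SM$, so $1/s_n\in\mathfrak B$. Therefore $w_n/s_n\in\mathfrak B$, and $F\in\mathfrak B$ by Lemma \ref{lem:inner}(a). \qed

\section{From the scalar transform to attenuated and nonlinear problems}\label{sec:transfer}

Throughout this section, $M$ is a convex domain, $\widehat\Gamma$ is the completion of $\Gamma$ relative to $M$, and $K$ is a compact subset of $M^\circ$.

\subsection{Meromorphic integrands}

\begin{theorem}\label{thm:transfer}
Let $\Phi\in L^\infty(SN)$ be meromorphic and supported over $K$. If $I\Phi=0$ almost everywhere on $\Gamma$, then $I\Phi=0$ almost everywhere on $\widehat\Gamma$.
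\end{theorem}

The use of exponentials in the proof is modelled on Forelli's lemma and the abstract F.~and M.~Riesz theorem, see \cite{Ga}.

\begin{proof}
The bounded function $u=I\Phi$ vanishes almost everywhere outside the compact set $E$ of geodesics which meet $K$ and do not belong to $\Gamma$. Fix an open set $O\Subset\widehat\Gamma$. We show that $u=0$ on $O$.

{\bf Step 1: a holomorphic first integral adapted to the missing data.} We claim that for each $R>0$ there is $w\in\A(M)$ with
\begin{equation}\label{eq:w}
w_0=0,\qquad\re w>-1\ \text{ on }E,\qquad\re w>R-1\ \text{ on }E\cap O .
\end{equation}
Choose a symmetric $h\in C_c^\infty(\widehat\Gamma)$ with $h\ge0$ and $h=1$ on $O$. The dual of $C^\infty(M)$ is $\E'(M)$, and the annihilator of $I_0^\star C_c^\infty(\Gamma)$ consists of the invisible distributions. By definition of $\widehat\Gamma$, these annihilate $I_0^\star h$. The Hahn--Banach theorem gives $h_j\in C_c^\infty(\Gamma)$, which we may take real and symmetric, with $I_0^\star(h-h_j)\to0$ in $C^\infty(M)$.

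By Proposition \ref{prop:known}(a) there are $r_j\in\I(M)$, tending to $0$ uniformly, with the same fiber averages as $(h-h_j)^\sharp$. We may take them real and even. Fix $j$ with $R|r_j|<1$, and put $F=(h-h_j)^\sharp-r_j$. This is a real, even first integral on $SM$ with $F_0=0$. By \eqref{eq:comm}, $w=R(F+iHF)$ belongs to $\A(M)$. On $E$ we have $h_j=0$, hence $\re w=Rh-Rr_j$. This proves \eqref{eq:w}.

{\bf Step 2: an inequality on $\B(M)$.} Fix $b\in\B(M)$, and $n\ge1$ such that all modes of $\Phi b$ are greater than $-n$. For every polynomial $p$, the function $\Phi\,b\,w^np(w)$ has only positive modes. By Santal\'o's formula,
\[
\int_Eu\,b\,w^np(w)\,d\mu=0 .
\]
By polynomial approximation, the same holds for every holomorphic function $p$ on the half-plane $\Pi=\{\re s>-1\}$, which contains the compact set $w(E)$. Consequently
\begin{equation}\label{eq:Psi}
\int_Eu\,b\,d\mu=\int_Eu\,b\,\Psi(w)\,d\mu
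\end{equation}
whenever $\Psi$ is holomorphic on $\Pi$ and $\Psi(s)=1+O(s^n)$ at $s=0$.

The variable $\zeta=s/(s+2)$ maps $\Pi$ onto the unit disc. For $\delta>0$, let $T_\delta(\zeta)$ be the Taylor polynomial of degree $n-1$ of $e^{\delta s}=\exp(2\delta\zeta/(1-\zeta))$, and set $\Psi=e^{-\delta s}T_\delta(\zeta)$. Then $\Psi=1+O(s^n)$. As $\delta\to0$ we have $T_\delta\to1$ uniformly on the disc, so $|\Psi(s)|\le(1+o(1))e^{-\delta\re s}$ on $\Pi$. Take $w$ from Step 1 with $R=\delta^{-2}$. Then $|\Psi(w)|\le1+o(1)$ on $E$, and $\Psi(w)\to0$ uniformly on $E\cap O$. Letting $\delta\to0$ in \eqref{eq:Psi}, we obtain
\begin{equation}\label{eq:ineq}
\Big|\int_Eu\,b\,d\mu\Big|\le\int_{E\setminus O}|u|\,|b|\,d\mu,\qquad b\in\B(M).
\end{equation}

{\bf Step 3: conclusion.} By Theorem \ref{thm:runge}, inequality \eqref{eq:ineq} extends to $b=\chi^\sharp$ for every $\chi\in C_c^\infty(O)$. Its right-hand side then vanishes, so $u=0$ almost everywhere on $O$.
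\end{proof}

\subsection{Attenuations, connections and metrics}

A connection and a Higgs field are encoded in a single function $A\in C^\infty(SN,\Cm^{r\times r})$ with modes $-1,0,1$, which we call a {\em pair}. Its parallel transport $C_A(\gamma)$ is the value at the end of $\gamma\in\G$ of the solution of $XU+AU=0$ which equals $Id$ at the start of $\gamma$.

\begin{theorem}\label{thm:three}
\begin{enumerate}
\item[(a)] Let $a\in C^\infty(N,\Cm)$, and let $f\in C^\infty(SN)$ be a finite sum of symmetric tensor fields supported in $K$. If $I_af=0$ on $\Gamma$, then $I_af=0$ on $\widehat\Gamma$.
\item[(b)] Let $A$ and $B$ be pairs which agree outside $K$. If $C_A=C_B$ on $\Gamma$, then $C_A=C_B$ on $\widehat\Gamma$.
\item[(c)] Let $g'$ be a simple metric on $N$ which agrees with $g$ outside $K$. If $\alpha_g=\alpha_{g'}$ on $\Gamma$, then $\alpha_g=\alpha_{g'}$ on $\widehat\Gamma$.
\end{enumerate}
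\end{theorem}

\begin{proof}
{\bf Proof of (a).} Let $b$ be a holomorphic solution of $Xb=a$. The function $\Phi=e^bf$ is meromorphic, and $I\Phi=e^bI_af$ on $\G$. Apply Theorem \ref{thm:transfer}.

{\bf Proof of (b).} Let $R_A$ and $R_B$ be given by Proposition \ref{prop:known}(c). Then
\[
\Phi:=X(R_A^{-1}R_B)=R_A^{-1}(A-B)R_B
\]
is meromorphic and supported over $K$. We have $I\Phi(\gamma)=0$ if and only if $R_A^{-1}R_B$ takes the same value at both ends of $\gamma$, and this is equivalent to $C_A(\gamma)=C_B(\gamma)$. Apply Theorem \ref{thm:transfer} to each entry of $\Phi$.

{\bf Proof of (c).} Choose $\chi\in C^\infty(N)$ equal to $0$ near $K$ and to $1$ near $N\setminus M^\circ$. Let $w$ be a holomorphic first integral of $(N,g')$. The metrics agree near $\supp\chi$, so $\chi w$ is a smooth function on the unit circle bundle of $g$. Moreover,
\[
\Phi:=X(\chi w)=(X\chi)\,w
\]
is meromorphic and supported over a compact subset of $M^\circ$. Its transform with respect to $g$ is
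\[
I\Phi=w\circ\alpha_g-w=w\circ\alpha_g-w\circ\alpha_{g'} .
\]
This vanishes on $\Gamma$, hence on $\widehat\Gamma$ by Theorem \ref{thm:transfer}. By Lemma \ref{lem:inner}(a) for $g'$, every smooth first integral $F$ of $(N,g')$ is a uniform limit of quotients of such functions $w$. Thus $F\circ\alpha_g=F\circ\alpha_{g'}$ on $\widehat\Gamma$. These first integrals separate the strictly outward unit vectors on $\partial N$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:complete}
Suppose that $\Gamma$ is complete for $M$, and let $a,f,A,B,g'$ be as in Theorem \ref{thm:three}.
\begin{enumerate}
\item[(a)] If $f$ is the sum of a function and a $1$-form and $I_af=0$ on $\Gamma$, then $f=Xp+ap$ for some $p\in C^\infty(N)$ vanishing on $\partial N$. In particular $f=0$ if $f$ is a function. If $f$ is a symmetric tensor field of any order and $If=0$ on $\Gamma$, then $f$ is a potential tensor.
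\item[(b)] If $C_A=C_B$ on $\Gamma$, then $B=u^{-1}Xu+u^{-1}Au$ for some $u\in C^\infty(N,GL_r(\Cm))$ with $u|_{\partial N}=Id$.
\item[(c)] If the distances $d_g(x,y)$ and $d_{g'}(x,y)$ agree whenever $x,y$ are the endpoints of a $g$-geodesic in $\Gamma$, then $g'=\psi^*g$ for a diffeomorphism $\psi$ of $N$ which fixes $\partial N$ pointwise.
\end{enumerate}
\end{corollary}

\begin{proof}
Here $\widehat\Gamma=\G$. With $\Gamma$ replaced by $\G$, the statements are the theorems of \cite{SU} and \cite{PSU2} for (a), of \cite{PS} for (b), and of \cite{PU} for (c). So (a) and (b) follow from Theorem \ref{thm:three}.

In (c), the pairs $(x,y)$ form an open subset of $\partial N\times\partial N$. The differential of the boundary distance at $(x,y)$ determines, and is determined by, the initial and final velocities of the geodesic from $x$ to $y$. Hence $\alpha_g=\alpha_{g'}$ on $\Gamma$, and therefore on $\G$. The function $d_g-d_{g'}$ on $\partial N\times\partial N$ then has zero differential off the diagonal. It is continuous and vanishes on the diagonal, so it is zero and \cite{PU} applies.
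\end{proof}

\section{A positivity criterion for completeness}\label{sec:criterion}

We first state a lemma on fiber averages of rough first integrals, which is proved in the appendix. Let $U$ be the interior of a convex domain. For $n\ge0$, let $\H_n$ be the Hilbert space of series $\psi=\sum_{k\ge-n}\psi_k$ on $SU$, with norm given by
\[
\|\psi\|_{\H_n}^2=\sum_k(1+k^2)^{-1}\|\psi_k\|^2_{L^2(SU)} .
\]

\begin{lemma}\label{lem:avg}
Let $f$ be a distribution with compact support in $U$, and let $n\ge0$. There are $C$ and $l$ with the following property. Suppose that $y=p\psi$ with $p\in C^\infty(S\overline U)$ and $\psi\in\H_n$, and that $Xy=0$ on $SU$. Then $y_0\in C^\infty(U)$ and
\[
|\langle f,y_0\rangle|\le C\|p\|_{C^l}\|\psi\|_{\H_n}.
\]
If moreover $f$ is invisible, then $\langle f,(h^\sharp y)_0\rangle=0$ for all $h\in C_c^\infty(\Gamma)$.
\end{lemma}

We now give the main result of the section. We write $\Delta$ for $\Delta_g$.

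\begin{theorem}\label{thm:criterion}
For a convex domain $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma$ is complete for $M$.
\item[(ii)] If $\rho$ and $\nu$ are finite nonnegative measures on $M$ and $\Delta\rho+\nu$ is invisible, then $\rho=\nu=0$.
\item[(iii)] There is a real $h\in C_c^\infty(\Gamma)$ with $I_0^\star h>0$ and $\Delta I_0^\star h>0$ on $M$.
\end{enumerate}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) hold for any compact subset of $N^\circ$ in place of $M$.
\end{theorem}

The duality between (ii) and (iii) is in the spirit of \cite{DS}. In the proof of (iii)$\Rightarrow$(i), the function $h$ provides a holomorphic integrating factor for a connection whose curvature has a sign. The use of such a connection in the Pestov identity comes from \cite{PSU1}. What is new is that the factor has modulus one on all unmeasured geodesics.

\begin{proof}
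{\bf Proof of (i)$\Rightarrow$(ii).} By (i), $\Delta\rho+\nu=0$. Pair this with $1+|z|^2$, which is positive and has positive Laplacian.

{\bf Proof of (ii)$\Rightarrow$(iii).} If (iii) fails, the subspace $\{(\Delta I_0^\star h,I_0^\star h):h\in C_c^\infty(\Gamma,\Rm)\}$ of $C(M,\Rm)^2$ misses the open cone of pairs of positive functions. By the Hahn--Banach theorem, it is annihilated by a nonzero pair $(\rho,\nu)$ of nonnegative measures. Then $\Delta\rho+\nu$ is invisible.

{\bf Proof of (iii)$\Rightarrow$(i).} We may take $h$ symmetric. Put $F=h^\sharp$, $\phi=F_0$ and $G=F+iHF$. Choose a convex domain $M'$ whose interior $U$ contains $M$, such that $\phi\ge c$ and $\Delta\phi\ge c$ on $M'$ for some $c>0$. For $\tau\ge1$ let
\[
P=X+i\tau X_\perp\phi,\qquad Q=X-i\tau X_\perp\phi ,
\]
where $X_\perp\phi$ acts by multiplication. By \eqref{eq:comm} we have $X(HF)=-X_\perp\phi$, so
\begin{equation}\label{eq:conj}
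P=e^{i\tau HF}Xe^{-i\tau HF},\qquad Q=e^{-i\tau HF}Xe^{i\tau HF}=e^{-\tau G}Xe^{\tau G}.
\end{equation}

{\bf Step 1: an estimate for negative modes.} Let $P_\perp=[P,V]=X_\perp-i\tau X\phi$. Using $X^2\phi+X_\perp^2\phi=\Delta\phi$, we find $[V,P_\perp]=P$ and $[P,P_\perp]=-\kappa V-i\tau\Delta\phi$. Therefore
\[
PVVP-VPPV=P_\perp VP-VPP_\perp=-P^2+V\kappa V+i\tau(\Delta\phi)V .
\]
The operators $P$ and $V$ are formally skew-adjoint on $L^2(SU)$. For $v\in C_c^\infty(SU)$ we thus obtain
\begin{equation}\label{eq:pestov}
\|VPv\|^2-\|Pv\|^2=\|PVv\|^2-(\kappa Vv,Vv)+\tau\big((\Delta\phi)\,iVv,v\big).
\end{equation}
By \eqref{eq:conj}, the first two terms on the right equal $\|X\zeta\|^2-(\kappa\zeta,\zeta)$ with $\zeta=e^{-i\tau HF}Vv$. This is an integral of index forms along geodesics without conjugate points, so it is nonnegative.

Apply \eqref{eq:pestov} to $v_{\le-1}$. Since $iV=|k|$ on $\Omega_k$ for $k<0$, the last term is at least $c\tau\|v_{\le-1}\|^2$. The function $P(v_{\le-1})$ has no positive modes, and agrees with $Pv$ in the modes $k\le-2$. On the left of \eqref{eq:pestov} its $k$-th mode has weight $k^2-1$, which is nonpositive for $k=-1,0$. Hence
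\begin{equation}\label{eq:est}
c\tau\,\|v_{\le-1}\|^2\le\|V(Pv)_{\le-2}\|^2,\qquad v\in C_c^\infty(SU).
\end{equation}

{\bf Step 2: exponentially small first integrals.} Fix $b\in\B(M')$, with no modes below $-n$ for some $n\ge0$. By \eqref{eq:conj}, $Q(e^{-\tau G}b)=0$. Put
\[
\psi'=(e^{-\tau G}b)_{\le1},\qquad q=Q\psi'=-Q\big((e^{-\tau G}b)_{\ge2}\big).
\]
The two expressions for $q$ show that $q\in\Omega_1\oplus\Omega_2$. Since $G-\phi$ has only positive modes, $\psi'$ is $e^{-\tau\phi}$ times a polynomial in $\tau$ with smooth coefficients. So $\psi'$ and $q$ are $O(e^{-c\tau/2})$ uniformly on $SM'$.

By \eqref{eq:est}, for $v\in C_c^\infty(SU)$,
\[
\Big|\int_{SU}vq\Big|=\Big|\int_{SU}v_{\le-1}\,q\Big|\le C\|q\|\,\|V(Pv)_{\le-2}\| .
\]
The Hahn--Banach theorem gives $\psi''\in\H_0$, with modes $k\ge2$ only and norm at most $C\|q\|$, such that $\int(Pv)\psi''=\int vq$ for all such $v$. The transpose of $P$ is $-Q$, so $Q\psi''=-q$. Set
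\[
\psi=\psi'+\psi'',\qquad y=e^{i\tau HF}\psi .
\]
Then $\|\psi\|_{\H_n}=O(e^{-c\tau/2})$, and $Xy=0$ by \eqref{eq:conj}. The distribution
\[
e^{\tau F}y-b=e^{\tau G}(\psi-e^{-\tau G}b)
\]
has modes $k\ge2$ only, so $(e^{\tau F}y)_0=b_0$ on $U$.

{\bf Step 3: conclusion.} Let $f\in\E'(M)$ be invisible. We have $e^{\tau F}-1=(e^{\tau h}-1)^\sharp$ with $e^{\tau h}-1\in C_c^\infty(\Gamma)$. Lemma \ref{lem:avg} therefore gives
\[
\langle f,b_0\rangle=\langle f,(e^{\tau F}y)_0\rangle=\langle f,y_0\rangle=O(\tau^le^{-c\tau/2}).
\]
Letting $\tau\to\infty$, we get $\langle f,b_0\rangle=0$ for all $b\in\B(M')$. Since $f$ has finite order, Theorem \ref{thm:runge} on $M'$ extends this to all $b\in\I(N)$. By Proposition \ref{prop:known}(a), $f=0$.
\end{proof}

In the next statement geodesics are labelled by their endpoints, so that a subset of $\G$ makes sense for every simple metric on $N$.

\begin{corollary}\label{cor:open}
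Suppose that $\Gamma$ is complete for a convex domain $M$. There are a reversal-invariant open set $\Gamma'\Subset\Gamma$, a convex domain $M'$ containing $M$ in its interior, and a $C^4$ neighborhood of $g$, such that $\Gamma'$ is complete for $M'$ with respect to every smooth metric in that neighborhood.
\end{corollary}

\begin{proof}
Take $h$ as in (iii), and $\Gamma'$ containing its support. The inequalities in (iii) hold on a slightly larger convex domain $M'$. Simplicity and strict convexity are open conditions on the metric, and $(h^\sharp)_0\in C^2(M')$ depends continuously on it. So (iii) persists.
\end{proof}

\begin{remark}
Replacing $M$ by $M'$, we see that Corollary \ref{cor:complete} also holds with $K=M$.
\end{remark}

\section{Two examples}\label{sec:examples}

\paragraph{Sources on a small arc.} Let $\Gamma$ consist of the geodesics with an endpoint in a given nonempty open arc of $\partial N$, and let $M$ be any convex domain. Use polar coordinates $(r,\vartheta)$ centered at $x\in\partial N$, in which $g=dr^2+J^2d\vartheta^2$. By \eqref{eq:santalo},
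\[
I_0^\star h=\int_{\partial N}h(x,\vartheta)\,\frac{\cos\vartheta}{J}\,ds(x).
\]
Let $\chi\ge0$ be a nonzero smooth function supported in the arc. Choose $h\in C_c^\infty(\Gamma)$ equal to $\chi(x)e^{n\vartheta}/\cos\vartheta$ near the geodesics meeting $M$. On $M$, uniformly in $x$,
\[
\Delta(e^{n\vartheta}/J)=e^{n\vartheta}\big(n^2J^{-3}+O(n)\big).
\]
So \eqref{eq:P} holds for large $n$, and Corollary \ref{cor:complete} applies. In particular, the travel times from an arbitrarily small arc of sources determine a simple metric which is known outside $M$.

\paragraph{Interior data.} Let $N$ be a Euclidean disc and let $D\Subset N^\circ$ be a nonempty open convex set whose boundary is not an ellipse. Boman \cite{Bo2} proved that a distribution supported in $\overline D$ vanishes if its Radon transform is supported in the set of supporting lines of $D$. In other words, the set $\Gamma$ of lines meeting $D$ is complete for $\overline D$. By Theorem \ref{thm:criterion}, some $h\in C_c^\infty(\Gamma)$ satisfies \eqref{eq:P} on $\overline D$, hence on a convex domain $M$ containing $\overline D$ in its interior. All lines in $\supp h$ meet a fixed open set $D'\Subset D$.

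Arguing as in Corollary \ref{cor:open}, we see that the geodesics meeting $D'$ are complete for $M$, for every metric $g$ which is $C^4$-close to the Euclidean one. They therefore determine a source in $M$ under any smooth attenuation, and a connection and Higgs field in $M$ up to gauge. Their travel times determine $g$ up to isometry among all simple metrics which agree with it outside $M$. None of these geodesics is close to being tangent to $\partial M$, so local theorems at convex boundary points do not apply to them.

\appendix

\section{Fiber averages of rough first integrals: proof of Lemma \ref{lem:avg}}\label{sec:app}

We use the calculus of wave front sets from \cite[Section 8.2]{Ho}. Arguments of this kind for holomorphic invariant distributions appear in \cite{Gu}. Let
\[
\mathcal Y=\{y\in H^{-1}_{\rm loc}(SU):\ \WF(y)\subset\{\xi(V)\ge0\}\},\qquad\mathcal Y_0=\{y\in\mathcal Y:Xy=0\}.
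\]
Choose a sequence of pseudodifferential operators $B_i$ with compactly supported kernels, microsupported in the open cone $\{\xi(V)<0\}$, whose elliptic sets cover that cone. The seminorms of $H^{-1}_{\rm loc}$ and the seminorms $\|B_iy\|_{C^j}$ make $\mathcal Y$ a Fr\'echet space, in which $\mathcal Y_0$ is closed.

\begin{proof}[Proof of Lemma \ref{lem:avg}]
{\bf Step 1: smoothness.} Let $y\in\mathcal Y_0$. Its wave front set lies in $\{\xi(X)=0\}$ and is invariant under the lifted geodesic flow. Along that flow, the derivative of $\xi(V)$ is $\xi([X,V])=\xi(X_\perp)$. If $\xi\ne0$ and $\xi(X)=\xi(V)=0$, then $\xi(X_\perp)\ne0$, so $\xi(V)$ changes sign along the orbit of $\xi$. Such a covector cannot belong to $\WF(y)$. Hence
\begin{equation}\label{eq:WF}
\WF(y)\cap\{\xi(V)=0\}=\emptyset ,
\end{equation}
and the fiber average $y_0$ is smooth. By the closed graph theorem, $y\mapsto y_0$ is continuous from $\mathcal Y_0$ to $C^\infty(U)$.

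{\bf Step 2: the estimate.} Let $\psi\in\H_n$ and $\chi\in C_c^\infty(U)$. In the coordinates $(z,\theta)$, the Fourier transform of $\chi\psi$ vanishes at angular frequencies below $-n$. So $\psi\in\mathcal Y$, and $(p,\psi)\mapsto p\psi$ maps $C^\infty(S\overline U)\times\H_n$ into $\mathcal Y$. This bilinear map is separately continuous by the closed graph theorem, hence jointly continuous. By Step 1, $|\langle f,y_0\rangle|$ is bounded on $\mathcal Y_0$ by a continuous seminorm of $\mathcal Y$. The estimate follows.

{\bf Step 3: the vanishing statement.} Let $\G_U$ be the open set of geodesics meeting $U$. The map $SU\to\G_U$ is a submersion with connected fibers, so $y$ is the pullback of a distribution $\tilde y$ on $\G_U$, and $\WF(y)$ is the pullback of $\WF(\tilde y)$. Multiplying $h$ by a cutoff equal to $1$ near the geodesics meeting $\supp f$, we may assume that $\supp h\subset\Gamma\cap\G_U$.

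There are $h_j\in C_c^\infty(\Gamma\cap\G_U)$ converging to $h\tilde y$ in H\"ormander's space $\mathcal D'_{\WF(\tilde y)}(\G_U)$. By continuity of pullbacks, $h_j^\sharp\to h^\sharp y$ in $\mathcal D'_{\WF(y)}(SU)$. By \eqref{eq:WF}, this implies $(h_j^\sharp)_0\to(h^\sharp y)_0$ in $C^\infty(U)$. Since $f$ is invisible, $\langle f,(h_j^\sharp)_0\rangle=0$ for all $j$, and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} K.~Astala, T.~Iwaniec and G.~Martin, {\em Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{BP} J.~Bohr and G.~P. Paternain, {\em The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math., 10 (2023).

\bibitem{Bo1} J.~Boman, {\em An example of non-uniqueness for a generalized Radon transform}, J. Anal. Math., 61 (1993).

\bibitem{Bo2} J.~Boman, {\em A hypersurface containing the support of a Radon transform must be an ellipsoid. II: The general case}, J. Inverse Ill-Posed Probl., 29 (2021).

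\bibitem{BQ} J.~Boman and E.~T. Quinto, {\em Support theorems for real-analytic Radon transforms}, Duke Math. J., 55 (1987).

\bibitem{DS} J.~Duval and N.~Sibony, {\em Polynomial convexity, rational convexity, and currents}, Duke Math. J., 79 (1995).

\bibitem{Fo} F.~Forstneri\v c, {\em Polynomial hulls of sets fibered over the circle}, Indiana Univ. Math. J., 37 (1988).

\bibitem{Ga} T.~W. Gamelin, {\em Uniform Algebras}, Prentice-Hall, 1969.

\bibitem{Gu} C.~Guillarmou, {\em Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom., 105 (2017).

\bibitem{Ho} L.~H\"ormander, {\em The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Kr} V.~P. Krishnan, {\em A support theorem for the geodesic ray transform on functions}, J. Fourier Anal. Appl., 15 (2009).

\bibitem{Mo} F.~Monard, {\em Inversion of the attenuated geodesic X-ray transform over functions and vector fields on simple surfaces}, SIAM J. Math. Anal., 48 (2016); arXiv:1503.07190.

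\bibitem{Na} F.~Natterer, {\em The Mathematics of Computerized Tomography}, Teubner and Wiley, 1986.

\bibitem{No} R.~G. Novikov, {\em An inversion formula for the attenuated X-ray transformation}, Ark. Mat., 40 (2002).

\bibitem{PS} G.~P. Paternain and M.~Salo, {\em The non-Abelian X-ray transform on surfaces}, arXiv:2006.02257.

\bibitem{PSU1} G.~P. Paternain, M.~Salo and G.~Uhlmann, {\em The attenuated ray transform for connections and Higgs fields}, Geom. Funct. Anal., 22 (2012).

\bibitem{PSU2} G.~P. Paternain, M.~Salo and G.~Uhlmann, {\em Tensor tomography on surfaces}, Invent. Math., 193 (2013).

\bibitem{PU} L.~Pestov and G.~Uhlmann, {\em Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math., 161 (2005).

\bibitem{SU} M.~Salo and G.~Uhlmann, {\em The attenuated ray transform on simple surfaces}, J. Differential Geom., 88 (2011).

\bibitem{StU} P.~Stefanov and G.~Uhlmann, {\em Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds}, J. Differential Geom., 82 (2009).

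\bibitem{SUV} P.~Stefanov, G.~Uhlmann and A.~Vasy, {\em Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math., 194 (2021).

\bibitem{St} G.~Stolzenberg, {\em Polynomially and rationally convex sets}, Acta Math., 109 (1963).

\bibitem{UV} G.~Uhlmann and A.~Vasy, {\em The inverse problem for the local geodesic ray transform}, Invent. Math., 205 (2016).

\bibitem{Ve} I.~N. Vekua, {\em Generalized Analytic Functions}, Pergamon Press, 1962.

\bibitem{A1} {\em Tensor tomography from two local theorems}, preprint, arXiv:2612.35865.

\bibitem{A2} {\em Local and global lens rigidity and tensor tomography on Riemannian surfaces}, preprint, arXiv:2612.40316.

\end{thebibliography}

\end{document}
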